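\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\W}{\mathbf W}
\newcommand{\E}{\mathbf E}
\newcommand{\p}{\mathfrak p}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title[Positive entropy on zero-dimensional groups]{Measures of positive entropy for higher rank actions on zero-dimensional groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The direct analogue of Rudolph's theorem is false for Ledrappier's three dot shift, and the known rigidity theorems for such systems make extra ergodicity or mixing assumptions. We describe the invariant measures of positive entropy without such assumptions, for every mixing expansive $\Z^d$-action of zero entropy by automorphisms of a zero-dimensional compact abelian group. Over the Pinsker factor in the entropy rank of the action, any invariant measure disintegrates into Haar measures of cosets. Outside one degenerate case, the subgroup involved is a function on an odometer. We deduce measure rigidity for linear cellular automata in any dimension and a criterion for disjointness.
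\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a free abelian group of rank $d$, written multiplicatively, and let $\Gamma^n$ denote its subgroup of $n$-th powers. Let $B$ be a finite abelian group of exponent $q$, and $X$ an infinite closed shift-invariant subgroup of $B^\Gamma$. Every expansive action of $\Gamma$ by automorphisms of an infinite zero-dimensional compact abelian group has this form \cite{Sc}. The character group $M$ of $X$ is a finitely generated module over $R=\Z[\Gamma]$, and $qM=0$.

For a prime ideal $\p\subset R$ containing a rational prime $p$, let $K_\p$ be the fraction field of $R/\p$ and $X_\p$ the dual group of $R/\p$. The \emph{dimension} of $\p$ is the transcendence degree of $K_\p$ over $\F_p$. Let $k\geq1$ be the largest dimension of a prime associated to $M$, and call the associated primes of dimension $k$ the \emph{leading primes}. The number $k$ is the entropy rank of $X$, the largest rank of a subgroup of $\Gamma$ that acts with positive entropy \cite{ELMW}. The basic example is Ledrappier's shift \cite{Le}, for which $d=2$, $k=1$ and $X=X_\p$ with $\p=(2,1+t_1+t_2)$.

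Let $\mu$ be a $\Gamma$-invariant probability measure on $X$. We denote by $\Pi$ the $\sigma$-algebra of those sets $A$ for which the partition $\{A,X\smallsetminus A\}$ has zero entropy under every subgroup of rank $k$. The conditional measures of $\mu$ with respect to $\Pi$ are written $\mu_x^\Pi$.

\begin{Theorem}\label{main}
Suppose that for every leading prime $\p$ the image of $\Gamma$ in $K_\p^\times$ has rank greater than $k$. Let $\mu$ be a $\Gamma$-invariant probability measure on $X$. Then there are closed subgroups $Y_x\leq X$, depending $\Pi$-measurably on $x$ and satisfying $Y_{\gamma x}=\gamma Y_x$, such that for a.e.~$x$
\[
\mu_x^\Pi\ \text{ is the Haar measure of the coset }\ x+Y_x .
\]
In particular, $Y_x$ is nontrivial on a set of positive measure if and only if some subgroup of rank $k$ has positive entropy.
\end{Theorem}

The hypothesis holds whenever Haar measure is mixing and has zero $\Gamma$-entropy, since then $\Gamma$ embeds in each $K_\p^\times$ and $k<d$. The full shift shows that it cannot be omitted.

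For tori and solenoids, positive entropy measures are described by the work of Rudolph \cite{Ru}, Katok and Spatzier \cite{KaS}, and Einsiedler and Lindenstrauss \cite{EL1,EL3}. The corresponding problem for zero-dimensional groups goes back to Kitchens and Schmidt \cite{KiS}; see also \cite{Bo}. It is complicated by the Frobenius map, which produces many subgroups invariant under $\Gamma^{p^n}$, and with them many ergodic measures of intermediate entropy \cite{KiS,E1}. Conditions that force an invariant measure to be a Haar measure were found by Host, Maass and Mart\'inez \cite{HMM}, Silberger \cite{Si}, Pivato \cite{Pi} and Sablik \cite{Sa} for one-dimensional cellular automata, and by Einsiedler \cite{E1,E2} for more general algebraic actions. These conditions combine positive entropy with further ergodicity or mixing properties of subactions. To our knowledge no description of all positive entropy measures was available, even for Ledrappier's shift. As in Rudolph's theorem, we obtain no information about the zero entropy part.

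In characteristic zero the subgroup $Y_x$ takes finitely many values. This fails here, but there is a substitute. Call $\p$ \emph{nondegenerate} if every subgroup of $\Gamma$ of rank $d-1$ contains a transcendence basis of $K_\p$. This implies the hypothesis of Theorem~\ref{main}, and is equivalent to it when $k=1$. A degenerate prime is generated, after a change of basis in $\Gamma$, by polynomials in $d-1$ of the variables. For $\Delta\leq\Gamma$, let $\cI(\Delta)$ be the $\sigma$-algebra of $\Delta$-invariant sets.

\begin{Theorem}\label{odometer}
Suppose that the leading primes are nondegenerate. There is an integer $N$, depending only on $X$, such that for every $\Gamma$-invariant probability measure $\mu$ the map $x\mapsto Y_x$ is measurable with respect to
\[
\bigvee_{n\geq1}\cI(\Gamma^{Nq^n}).
\]
If $\mu$ is ergodic under $\Gamma^{Nq}$, then $\mu$ is invariant under translation by a closed $\Gamma$-invariant subgroup $Y$, and its image in $X/Y$ has zero entropy under every subgroup of rank $k$.
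\end{Theorem}

For ergodic $\mu$ the displayed $\sigma$-algebra is an odometer factor. When $M=R/\p$ we obtain the following form of Rudolph's theorem.

\begin{Theorem}\label{haar}
Let $\p$ be nondegenerate, of dimension $k\geq1$. There is an integer $N'$ such that Haar measure is the only $\Gamma$-invariant probability measure on $X_\p$ that is ergodic under $\Gamma^{N'}$ and has positive entropy under some subgroup of rank $k$. For Ledrappier's shift one may take $N'=2$.
\end{Theorem}

No single element of $\Gamma$ is required to be ergodic. Nondegeneracy is needed: if $\lambda$ is Haar measure on Ledrappier's shift $Z$, then $(\frac12\delta_0+\frac12\lambda)^{\otimes\Z}$ is a counterexample for the $\Z^3$-action on $Z^\Z$.

As an illustration, let $F$ be a linear cellular automaton on $\F_p^{\Z^k}$, given by a Laurent polynomial $f$ whose support lies in no affine hyperplane. Its natural extension is $X_\p$ with $\p=(p,t_{k+1}-f)$. This prime is nondegenerate, since the Newton polytope of $t_{k+1}-f$ has interior. So a measure invariant under $F$ and the shifts is the uniform Bernoulli measure as soon as it has positive shift entropy and is ergodic under the joint action of their $N'$-th powers.

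Einsiedler and Ward \cite{EW} proved disjointness results for systems that differ in their entropy geometry. Theorem~\ref{odometer} gives an exact criterion.

\begin{Theorem}\label{disjoint}
Let $\p_1,\p_2$ be nondegenerate primes of positive dimension, each containing a rational prime. The actions of $\Gamma$ on $X_{\p_1}$ and $X_{\p_2}$, with Haar measure, have a joining other than the product if and only if
\[
\p_1\cap\Z[\Gamma^n]=\p_2\cap\Z[\Gamma^n]\qquad\text{for some }n\geq1.
\]
\end{Theorem}

The proofs rest on the idea of Einsiedler and Lindenstrauss in \cite{EL2}, which has its roots in \cite{KaS,EL1}. One conditions on a $\sigma$-algebra that records the leafwise measures in one direction, after which these measures are Haar measures. Computing entropy in a second way shows that the conditioning has cost nothing. In \cite{EL2} the two computations use the past and the future of one element. Here they use different orderings of subgroups of rank $k$, and valuations of rational rank $k$ replace Lyapunov exponents. Proposition~\ref{lower} is modelled on the entropy inequality of \cite{EL1}, and Proposition~\ref{upper} is related to the half-space entropy formulas of \cite{E2,EW}. From algebra we use Cohen's structure theorem and Kuhlmann's stability theorem \cite{Ku}.

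\section{Preliminaries on entropy contributions}

All $\sigma$-algebras are taken modulo null sets, and \emph{invariant} means $\Gamma$-invariant. The letter $\Lambda$ always denotes a subgroup of $\Gamma$ of rank $k$. For invariant $\sigma$-algebras $\cA,\cB$, let $h(\Lambda,\cA|\cB)$ be the entropy of $\Lambda$ on the factor $\cA$, conditioned on $\cB$. We omit $\cA$ when it is the Borel $\sigma$-algebra, and $\cB$ when it is trivial. The Abramov--Rokhlin formula \cite{WZ} reads
\begin{equation}\label{AR}
h(\Lambda,\cA\vee\cA'|\cB)=h(\Lambda,\cA|\cB)+h(\Lambda,\cA'|\cA\vee\cB).
\end{equation}

A subgroup $V\leq M$ generates a $\sigma$-algebra $\sigma(V)$ on $X$. Put
\[
H_\cB(V|V')=H_\mu\bigl(\sigma(V)\,\big|\,\sigma(V')\vee\cB\bigr).
\]
This is at most $\log[V+V':V']$, with equality for Haar measure and trivial $\cB$. It is unchanged if an element of $\Gamma$ is applied to both $V$ and $V'$. By martingale convergence,
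\begin{equation}\label{mart}
H_\cB(P|V')=\inf\{H_\cB(P|P'):P'\leq V'\text{ finite}\}\qquad\text{for finite }P.
\end{equation}
Fix a basis of $\Lambda$ and let $Q_n\subset\Lambda$ be the box with $n^k$ elements. For a finite subgroup $E\leq M$ put $E_n=\sum_{\lambda\in Q_n}\lambda E$. Then $h(\Lambda|\cB)=\sup_E\lim_n n^{-k}H_\cB(E_n)$.

The $\sigma$-algebra $\Pi$ is defined for any measure-preserving action of $\Gamma$, and does not change when $\Gamma$ is replaced by a subgroup of finite index. The next lemma is well known (cf.~\cite{GTW}).

\begin{Lemma}\label{descent}
Let $\pi:(\tilde X,\tilde\mu)\to(X,\mu)$ be a factor map of $\Gamma$-actions, with corresponding $\sigma$-algebras $\tilde\Pi$ and $\Pi$. Then $\pi_*\tilde\mu_x^{\tilde\Pi}=\mu^\Pi_{\pi x}$ a.e.
\end{Lemma}

\begin{proof}
Let $f$ be bounded and $\tilde\Pi$-measurable. In the relatively independent joining of countably many copies of $\tilde X$ over $X$, the averages $\frac1n\sum_{j\leq n}f(x_j)$ converge to $\E(f|X)$. A join of zero entropy factors has zero entropy, so $\E(f|X)$ is $\Pi$-measurable. Hence $\int fg=\int f\,\E(g|\Pi)$ for every bounded function $g$ on $X$. As $\pi^{-1}\Pi\subset\tilde\Pi$, this gives $\E(g|\tilde\Pi)=\E(g|\Pi)$.
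\end{proof}

\subsection{A standard form for the dual module}\label{standard}

Let $\W_e(K)$ be the ring of Witt vectors of length $e$ over $K$ \cite[Ch.~II]{Se}. We say that a module is \emph{standard} if it has the form
\begin{equation}\label{std}
M_0\oplus\bigoplus_{j\in J}\W_{e_j}(K_j).
\end{equation}
Here $J$ is finite, each $K_j$ is the field of a leading prime, and $\gamma\in\Gamma$ acts on $\W_{e_j}(K_j)$ through the Teichm\"uller lift of its image in $K_j$. The module $M_0$ is finitely generated and killed by $q$, and its associated primes have dimension less than $k$.

\begin{Lemma}\label{embed}
For large $n$, the module $M$ embeds $\Gamma^{q^n}$-equivariantly in a standard module.
\end{Lemma}

\begin{proof}
The leading primes are minimal in the support of $M$. By primary decomposition, $M$ therefore embeds in $M_0\oplus\bigoplus_\p M_\p$, where $M_0$ is as above and $\p$ runs over the leading primes. The localization $M_\p$ has finite length over an Artinian local quotient $A$ of $R_\p$. Its residue field is $K=K_\p$, of characteristic $p$ dividing $q$.

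By Cohen's theorem \cite[\S29]{Ma} there is a complete discrete valuation ring $C$ with uniformizer $p$ and residue field $K$, and $C$ maps to every complete local ring with residue field $K$ so as to induce the identity on $K$. Using a map $C\to A$, write $M_\p$ as a finite sum of $C$-modules $C/p^e$. The ring $\W_e(K)$ is Artinian local of characteristic $p^e$, so a map $C\to\W_e(K)$ embeds $C/p^e$ in it.

In an Artinian local ring of residue characteristic $p$, two units with the same residue have the same $p^n$-th power once $n$ is large. So if $c\in C$ has the same residue as $\gamma$, then $\gamma^{p^n}$ acts on $M_\p$ as $c^{p^n}$. For the same reason, the image of $c^{p^n}$ in $\W_e(K)$ is the Teichm\"uller lift of $\gamma^{p^n}$.
\end{proof}

Dually we get a surjection $\pi:\tilde X\to X$. The unique lift of $\mu$ that is invariant under $\ker\pi$ is $\Gamma^{q^n}$-invariant. If Theorem~\ref{main} holds for this lift, with subgroups $\tilde Y_x$, then by Lemma~\ref{descent} it holds for $\mu$, with $Y_{\pi x}=\pi\tilde Y_x$. The equivariance and $\Pi$-measurability of $Y_x$ are automatic, since $\mu^\Pi_x$ determines $Y_x$. The measurability statement in Theorem~\ref{odometer} descends too, by the mean ergodic theorem. The hypotheses on the fields $K_\p$ pass to subgroups of finite index. \emph{We therefore assume, until the last paragraph of \S\ref{sec4}, that $M$ has the form \eqref{std}.}

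List the Witt coordinates of $m\in M$ as $m_1,\dots,m_r$. We take the summands in any order, and within a summand we go from the last coordinate to the first. Then
\[
M_i=\{m:m_l=0\text{ for }l>i\},\qquad 0\leq i\leq r,
\]
is a chain of submodules. If $m_i$ is the coordinate of index $a\geq0$ in $\W_e(K)$, then $L_i=M_i/M_{i-1}$ is a copy of $K$ on which $\gamma$ acts as multiplication by $\gamma^{p^a}$. We regard $L_i$ as a field equipped with this homomorphism $\Gamma\to L_i^\times$. Put
\[
h_i(\Lambda|\cB)=h\bigl(\Lambda,\sigma(M_i)\,\big|\,\sigma(M_{i-1})\vee\cB\bigr).
\]

Let $F$ be the subfield of $L=L_i$ generated by $\Lambda$. Set $\ell_i(\Lambda)=[L:F]\log p$ if this degree is finite, and $\ell_i(\Lambda)=0$ otherwise. In the second case $\Lambda$ satisfies a nontrivial polynomial relation, so $\dim_{\F_p}E_n=O(n^{k-1})$ for every finite $E\leq L$. In the first case, if $E$ contains an $F$-basis of $L$, then for each $b\in L$
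\begin{equation}\label{folner}
[L:F]\,n^k\leq\dim E_n\leq\dim(E_n+bE_n)\leq[L:F]\,n^k+O(n^{k-1}).
\end{equation}
Indeed, multiplication by a common denominator carries $E+bE$ into the free $\F_p[\Lambda]$-module on this basis. In both cases $h_i(\Lambda|\cB)\leq\ell_i(\Lambda)$.

The estimate from the second case applies to each quotient in a prime filtration of $M_0$. By \eqref{AR} it follows that $\sigma(M_0)\subset\Pi$ and
\begin{equation}\label{sum}
h(\Lambda|\cB)=\sum_{i=1}^r h_i(\Lambda|\cB)<\infty .
\end{equation}
Applying this to Haar measure, we find that for every finite $E\leq M$
\begin{equation}\label{growth}
\lim_n n^{-k}\log|E_n|\leq\sum_i\ell_i(\Lambda).
\end{equation}

\subsection{Places and weights}

A \emph{place} of $L_i$ is a valuation $w:L_i^\times\to\R$ such that the homomorphism $v=w|_\Gamma$ has image of rank $k$. We call $v$ the \emph{weight} of $w$. Let $\kappa_w$ be the residue field, and $S_i(v)$ the set of places of $L_i$ of weight $v$. The fields $L_i$ coming from one summand have the same weights, as their places differ only by scalar factors.

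Let $v_0:\Lambda\to\R$ be an injective homomorphism. If $\ell_i(\Lambda)=0$, no valuation of $L_i$ extends $v_0$. Otherwise $v_0$ extends uniquely to a valuation of $F=\F_p(\Lambda)$, with value group $v_0(\Lambda)$ and residue field $\F_p$. Since the rational rank equals the transcendence degree, the stability theorem \cite{Ku} says that all finite extensions of this valued field are defectless. So in both cases
\begin{equation}\label{defect}
\sum_{w|_\Lambda=v_0}[w(L_i^\times):v_0(\Lambda)]\,\log|\kappa_w|=\ell_i(\Lambda).
\end{equation}
In particular $L_i$ has places, and $S_i(v)$, $\kappa_w$ and $w(L_i^\times)/v(\Gamma)$ are finite. Distinct places in $S_i(v)$ are inequivalent, so the weak approximation theorem applies to them. We write $\ell_i(\Lambda,v)$ for the part of the sum \eqref{defect} that comes from $S_i(v)$.

The polynomials defining addition and subtraction of Witt vectors have integer coefficients, and are homogeneous when the coordinate of index $a$ is given degree $p^a$. Hence for $w\in S_i(v)$,
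\begin{equation}\label{carry}
w\bigl((m\pm m')_i-(m_i\pm m_i')\bigr)\geq\min\{w'(m_l),\,w'(m'_l):l>i,\ w'\in S_l(v)\}.
\end{equation}
It follows that
\[
M^v_t=\{m: w(m_i)\geq t\text{ for all $i$ and all }w\in S_i(v)\}
\]
is a subgroup of $M$. It contains $M_0$, and $\gamma M_t^v=M^v_{t+v(\gamma)}$. The cosets of its annihilator will serve as plaques of the leaves in direction $v$. The next lemma says that $\ker v$ acts equicontinuously along them.

\begin{Lemma}\label{periodic}
Let $N_v$ be the product of the numbers $|\kappa_w|-1$ over all places of weight $v$. Each element of $M/M_t^v$ is fixed by $(\ker v)^{N_vq^n}$ for some $n$.
\end{Lemma}

\begin{proof}
Let $u\in\ker v$ and let $w$ have weight $v$. Then $w(u^{N_v}-1)>0$. The characteristic divides $q$, so $u_n=u^{N_vq^n}$ tends to $1$ in the topology of $w$. Subtraction of Witt vectors is given by polynomials, so the coordinates of $u_nm-m$ tend to $0$ at all places of weight $v$. Apply this to a basis of $\ker v$.
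\end{proof}

\subsection{A lower bound for entropy}

Let $v$ be a weight of $L=L_i$. Inside $H_\cB$ we identify subgroups of $L$ with their preimages in $M_i$. Call $s\in\R^{S_i(v)}$ \emph{generic} if the sets $s_w+w(L^\times)$ are pairwise disjoint. For generic $s$ let
\[
L^s_{\geq\tau}=\{a\in L: w(a)+s_w\geq\tau\text{ for all }w\in S_i(v)\},
\]
and define $L^s_{>\tau}$ in the same way. By weak approximation, the index $[L^s_{\geq\tau}:L^s_{>\tau}]$ is $|\kappa_w|$ if $\tau\in s_w+w(L^\times)$. We call such a $\tau$ a \emph{jump}; at all other $\tau$ the index is $1$. The \emph{normalized entropy contribution} of $v$ is
\begin{equation}\label{contribution}
D_i(v|\cB)=\inf_{s\text{ generic}}\ \frac{\sum_\tau H_\cB(L^s_{\geq\tau}|L^s_{>\tau})}{\sum_\tau\log[L^s_{\geq\tau}:L^s_{>\tau}]},
\end{equation}
where $\tau$ runs over the finitely many jumps modulo $v(\Gamma)$.

\begin{Proposition}\label{lower}
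For every weight $v$ of $L_i$, every $\Lambda$ and every invariant $\cB$,
\[
h_i(\Lambda|\cB)\geq D_i(v|\cB)\,\ell_i(\Lambda).
\]
\end{Proposition}

\begin{proof}
We may assume $\ell_i(\Lambda)>0$. Let $E\leq L$ be as in \eqref{folner}, and put $V=E_n$ and $S=S_i(v)$. For fixed $b\in L^\times$, the space $V\cap bV$ has codimension $O(n^{k-1})$ in $V$ and in $bV$. All implied constants below are independent of $s$ and $n$. We will choose $s$ so that the jumps of $V$ are spread evenly over the classes in \eqref{contribution}.

For a finite subspace $U\leq L$ and a generic $s$, let $G_w(U,s)$ be the graded subspace of
\[
\operatorname{gr}_wL=\bigoplus_\tau\{w\geq\tau\}/\{w>\tau\}
\]
whose component of degree $\tau$ is the image of $U\cap L^s_{\geq\tau+s_w}$. It is spanned by the leading terms of the \emph{$w$-dominant} elements of $U$. These are the $a\neq0$ for which $w'(a)+s_{w'}$ is smallest at $w'=w$. We have $\sum_w\dim G_w(U,s)=\dim U$. Consequently, if $U'\leq U$, then $G_w(U',s)$ has codimension at most $\dim U/U'$ in $G_w(U,s)$. Put
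\[
n_w(s)=\dim G_w(V,s),\qquad \nu_w=[w(L^\times):v(\Gamma)]\,[\kappa_w:\F_p],\qquad \nu=\sum_w\nu_w.
\]

We claim that some generic $s$ satisfies
\begin{equation}\label{balance}
n_w(s)\geq\frac{\nu_w}{\nu}\dim V-O(n^{k-1})\qquad\text{for all }w\in S.
\end{equation}
Fix $\eta>0$ in $v(\Gamma)$. Choose $b_w\in L$ with $w(b_w)=\eta$ and $w'(b_w)=0$ for the other $w'\in S$. Increasing $s_w$ by $\eta$ has the same effect on the numbers $n_{w'}$ as replacing $V$ by $b_wV$. It therefore changes them by $O(n^{k-1})$.

Now fix a generic $s^0$, and consider the generic points $s^0-\eta z$ with $z\in\Z_{\geq0}^S$ and $\sum z_w=Z$. Label $z$ by some $w$ for which $n_w(s^0-\eta z)\geq(\nu_w/\nu)\dim V$. If $Z$ is large in terms of $V$ and $z_w=0$, then $V$ has no $w$-dominant element, so the label of $z$ is not $w$. By Sperner's lemma, some cell of the standard triangulation of this simplex carries all the labels. Its vertices differ by at most $1$ in each coordinate, so any of them gives \eqref{balance}.

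Fix such an $s$ and write $G_w=G_w(V,s)$. Given a nonzero homogeneous $\beta\in\operatorname{gr}_wL$, choose $b\in L$ with leading term $\beta$ at $w$ and with $w'(b)\leq w(b)$ for all $w'\in S$. If $a\in V\cap bV$ is $w$-dominant, then so is $a/b\in V$. Hence $G_w(V\cap bV,s)\subset G_w\cap\beta G_w$, and
\[
\dim G_w/(G_w\cap\beta G_w)=O(n^{k-1}).
\]
Take for $\beta$ a generator of $\kappa_w^\times$. We see that all but $O(n^{k-1})$ nonzero components of $G_w$ are \emph{full}, that is, equal to the whole component of $\operatorname{gr}_wL$. Next let the degree of $\beta$ run over representatives of $w(L^\times)/v(\Gamma)$. We see that the parts of $G_w$ lying over the different classes have equal dimensions up to $O(n^{k-1})$. By \eqref{balance}, each class of jumps therefore contains at least $\nu^{-1}\dim V-O(n^{k-1})$ jumps whose component is full.

At such a jump $L^s_{\geq\tau}=(V\cap L^s_{\geq\tau})+L^s_{>\tau}$, so
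\[
H_\cB(V\cap L^s_{\geq\tau}\,|\,V\cap L^s_{>\tau})\geq H_\cB(L^s_{\geq\tau}|L^s_{>\tau}).
\]
The denominator in \eqref{contribution} equals $\nu\log p$. The chain rule now gives
\[
H_\cB(V|M_{i-1})\geq D_i(v|\cB)\dim V\log p-O(n^{k-1}).
\]
Divide by $n^k$ and let $n\to\infty$.
\end{proof}

\subsection{An upper bound for entropy}

Each injective homomorphism $v_0:\Lambda\to\R$ orders $\Lambda$, and entropy may be computed using the past of any of these orders. Let $\cV$ be the finite set of those weights of $L_1,\dots,L_r$ that extend $v_0$.

\begin{Proposition}\label{upper}
Let $\cB$ and $\cB_v$, $v\in\cV$, be invariant $\sigma$-algebras such that $\cB_v\subset\cB\vee\sigma(M^v_t)$ for all $t$. Then
\[
h(\Lambda|\cB)\leq\sum_{i,v}D_i(v|\cB_v)\,\ell_i(\Lambda,v),
\]
where the sum is over the pairs with $v\in\cV$ and $S_i(v)\neq\emptyset$.
\end{Proposition}

\begin{proof}
If $\cV$ is empty, both sides vanish by \eqref{sum} and \eqref{defect}. Otherwise fix $\epsilon>0$, and for each pair $(i,v)$ fix a generic $s\in\R^{S_i(v)}$. Places of different $L_i$ are regarded as different. We first merge these filtrations for a single weight, then merge the weights, and finally count.

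\emph{Step 1.} For $T>0$ define $\rho_v:M\to\R\cup\{\infty\}$ by
\[
\rho_v(m)=\min\{w(m_i)+s_w-iT:1\leq i\leq r,\ w\in S_i(v)\}.
\]
Then $\rho_v(\gamma m)=\rho_v(m)+v(\gamma)$. Take $T>2\max|s_w|$, outside a countable set, so that the sets $s_w-iT+w(L_i^\times)$ are disjoint. By \eqref{carry}, the sets $\{\rho_v\geq t\}$ and $\{\rho_v>t\}$ are subgroups. They differ only when $t=\tau-iT$ for a jump $\tau$ of some $L=L_i$. In that case, again by \eqref{carry}, the $i$-th coordinate identifies their quotient with $L^s_{\geq\tau}/L^s_{>\tau}$. We claim that for large $T$
\begin{equation}\label{step1}
H_\cB(\rho_v\geq t\,|\,\rho_v>t)\leq H_{\cB_v}(L^s_{\geq\tau}|L^s_{>\tau})+\epsilon .
\end{equation}

By invariance only finitely many $\tau$ need be considered. Choose a finite subgroup $P$ of the preimage of $L^s_{\geq\tau}$ in $M_i$ that maps onto the quotient. For large $T$ the left side of \eqref{step1} equals $H_\cB(P|\rho_v>t)$. The group $\{\rho_v>t\}$ contains some $M^v_{t'}$, so this is at most $H_{\cB_v}(P|\rho_v>t)$. Any finite subset of the preimage of $L^s_{>\tau}$ lies in $\{\rho_v>\tau-iT\}$ for large $T$. So \eqref{step1} follows from \eqref{mart}. We fix such a $T$.

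\emph{Step 2.} Put an inner product on $(\Gamma/\Lambda)\otimes\R$ and fix $v_*\in\cV$. For $v\in\cV$ the functional $v-v_*$ vanishes on $\Lambda$, and so is represented by a vector $\bar v$ in this space. Given $T'>0$, set
\[
\rho=\min_{v\in\cV}(\rho_v+b_v),\qquad b_v=T'|\bar v|^2+O(1),
\]
with the bounded terms chosen so that the functions $\rho_v+b_v$ have no finite value in common. Then $\rho(\lambda m)=\rho(m)+v_0(\lambda)$ for $\lambda\in\Lambda$.

The image of $\ker v$ in $(\Gamma/\Lambda)\otimes\R$ is a lattice. Choose $\gamma\in\ker v$ with image at bounded distance from $2T'\bar v$. For $v'\in\cV$ we have $v'(\gamma)=(v'-v)(\gamma)$, and hence
\[
b_v-b_{v'}+v'(\gamma)=-T'|\bar v-\bar v'|^2+O(1).
\]
Thus the group $\gamma\{\rho\geq t+b_v\}$ is defined by $\rho_v\geq t$ together with lower bounds for the other $\rho_{v'}$, and these bounds tend to $-\infty$ as $T'\to\infty$. The same is true with strict inequalities.

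Let $t$ be a jump of $\rho_v$; there are finitely many modulo $v_0(\Lambda)$. By the choice of the $b_v$, the quotient of $\gamma\{\rho\geq t+b_v\}$ by $\gamma\{\rho>t+b_v\}$ injects into $\{\rho_v\geq t\}/\{\rho_v>t\}$. For large $T'$ this injection is onto, and by \eqref{mart}
\begin{equation}\label{step2}
H_\cB(\rho\geq t+b_v\,|\,\rho>t+b_v)\leq H_\cB(\rho_v\geq t\,|\,\rho_v>t)+\epsilon .
\end{equation}
We fix such a $T'$.

\emph{Step 3.} Let $t_1,\dots,t_a$ represent the jumps of $\rho$ modulo $v_0(\Lambda)$. Their number is $\sum_{i,w}[w(L_i^\times):v_0(\Lambda)]$, which does not depend on our choices. Put
\[
g_j=\log\bigl[\{\rho\geq t_j\}:\{\rho>t_j\}\bigr],\qquad H_j=H_\cB(\rho\geq t_j\,|\,\rho>t_j).
\]
By \eqref{defect}, $\sum_jg_j=\sum_i\ell_i(\Lambda)$.

Filter a finite subgroup $E\leq M$ by $\rho$. If $E$ is large enough, the step at $t_j$ has logarithmic index $g_j$, and by \eqref{mart} its conditional entropy is at most $H_j+\epsilon$. The same then holds for $E_n$ at each of the distinct jumps $t_j+v_0(\lambda)$, $\lambda\in Q_n$. At every other step, including the bottom one $E_n\cap\{\rho=\infty\}$, the conditional entropy is at most the logarithmic index. Therefore
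\[
H_\cB(E_n)\leq\log|E_n|-n^k\sum_j(g_j-H_j-\epsilon).
\]
With \eqref{growth} this gives $h(\Lambda|\cB)\leq\sum_jH_j+a\epsilon$.

By \eqref{step1} and \eqref{step2}, $\sum_jH_j-2a\epsilon$ is at most the sum over $(i,v)$ of $\ell_i(\Lambda,v)$ times the quotient in \eqref{contribution}, taken for $\cB_v$ and the chosen $s$. Since $\epsilon$ and the $s$ were arbitrary, the proposition follows.
\end{proof}

Together the two bounds show that entropy has the same density in every direction.

\begin{Theorem}\label{density}
There are numbers $c_i(\cB)\in[0,1]$, which do not increase as the invariant $\sigma$-algebra $\cB$ grows, with the following properties.
\begin{enumerate}
\item $h_i(\Lambda|\cB)=c_i(\cB)\,\ell_i(\Lambda)$ for every $\Lambda$.
\item Let $v$ be a weight of $L_i$, and let $\cB'$ be invariant with $\cB\subset\cB'\subset\cB\vee\sigma(M^v_t)$ for all $t$. Then $c_i(\cB')=c_i(\cB)$.
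\end{enumerate}
\end{Theorem}

\begin{proof}
Let $v$ and $\cB'$ be as in (2), and let $v$ be injective on $\Lambda$. Take $v_0=v|_\Lambda$, $\cB_v=\cB'$, and $\cB_{v'}=\cB$ for the other $v'\in\cV$. By \eqref{sum}, \eqref{defect} and the two propositions,
\begin{align*}
\sum_l h_l(\Lambda|\cB)&\leq\sum_{l,v'}D_l(v'|\cB_{v'})\,\ell_l(\Lambda,v')\\
&\leq\sum_{l,v'}h_l(\Lambda|\cB_{v'})\frac{\ell_l(\Lambda,v')}{\ell_l(\Lambda)}\leq\sum_l h_l(\Lambda|\cB).
\end{align*}
The last two inequalities hold term by term, so they are equalities term by term. In particular
\begin{equation}\label{equal}
D_i(v|\cB')=\frac{h_i(\Lambda|\cB')}{\ell_i(\Lambda)}=\frac{h_i(\Lambda|\cB)}{\ell_i(\Lambda)} .
\end{equation}
By \eqref{defect}, every $\Lambda$ with $\ell_i(\Lambda)>0$ occurs here for some $v$. Taking $\cB'=\cB$ and using Proposition~\ref{lower} again, we see that the right side of \eqref{equal} is at most the same ratio for any other such subgroup. So this ratio is a number $c_i(\cB)$ independent of $\Lambda$. This proves (1), since both sides vanish when $\ell_i(\Lambda)=0$. Part (2) is now contained in \eqref{equal}.
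\end{proof}

\section{Proof of Theorem~\ref{main}}

Fix a weight $v$ of one of the fields $L_i$. We first check that conditioning on sets that are periodic under $\ker v$ costs no entropy. This is where the hypothesis on the rank is used.

\begin{Lemma}\label{zero}
$\cI((\ker v)^n)\subset\Pi$ for every $n\geq1$.
\end{Lemma}

\begin{proof}
A free abelian group of finite rank is not a finite union of subgroups of lower rank. The group $\ker v$ has rank $d-k$. By hypothesis, the elements of $\Gamma$ that have finite order in $K_j^\times$ form a subgroup of rank less than $d-k$. So some $u_1\in\ker v$ has infinite order, and hence is transcendental, in every $K_j$.

For $a<k$, the elements of $\Gamma$ that are algebraic over $u_1,\dots,u_a$ in $K_j$ form a proper subgroup with torsion-free quotient. We can therefore choose $u_2,\dots,u_k$ successively so that $u_1,\dots,u_k$ is a transcendence basis of every $K_j$. The group $\Lambda_0$ that they generate has $\ell_i(\Lambda_0)>0$ for all $i$.

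Let $\cA=\cI((\ker v)^n)$. An infinite subgroup of $\Lambda_0$ acts trivially on $\cA$, so $h(\Lambda_0,\cA)=0$. By \eqref{AR}, $h(\Lambda_0|\cA)=h(\Lambda_0)$. By \eqref{sum} and Theorem~\ref{density}(1), conditioning on $\cA$ lowers none of the numbers $c_i$. Hence $h(\Lambda|\cA)=h(\Lambda)<\infty$ for every $\Lambda$, and \eqref{AR} gives $h(\Lambda,\cA)=0$.
\end{proof}

For $t\in v(\Gamma)$ put $\cF_t=\Pi\vee\sigma(M_t^v)$. Put also
\[
\cA_v=\bigvee_n\cI\bigl((\ker v)^{N_vq^n}\bigr),
\]
so that $\cA_v\subset\Pi$ by the lemma.

\begin{Lemma}\label{leaf}
There are closed subgroups $I^t_x$ of the annihilator of $M^v_t$, depending $\cA_v$-measurably on $x$, such that $\mu_x^{\cF_t}$ is a.e.\ the Haar measure of $x+I_x^t$.
\end{Lemma}

\begin{proof}
Let $\chi_m$ be the character corresponding to $m\in M$. The Fourier coefficients of the translate of $\mu_x^{\cF_t}$ by $-x$ are the values at $x$ of the functions
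\[
\phi_m=\overline{\chi_m}\;\E(\chi_m|\cF_t).
\]
The function $\phi_m$ depends only on $m$ modulo $M_t^v$. Since $\ker v$ preserves $\cF_t$, we have $\phi_m\circ u=\phi_{um}$ for $u\in\ker v$. By Lemma~\ref{periodic}, $\phi_m$ is $\cA_v$-measurable, and hence $\cF_t$-measurable.

Taking conditional expectations in the identity $\E(\chi_m|\cF_t)=\chi_m\phi_m$ now yields $\chi_m\phi_m=\chi_m\phi_m^2$. So $\phi_m$ takes only the values $0$ and $1$. The characters at which a probability measure has Fourier coefficient $1$ form a subgroup. The translated measure is therefore the Haar measure of the annihilator $I_x^t$ of $\{m:\phi_m(x)=1\}$.
\end{proof}

The $\sigma$-algebras $\cF_t$ decrease with $t$, so the groups $I_x^t$ increase. Also $I^t_{\gamma x}=\gamma I_x^{t+v(\gamma)}$. Thus
\[
Y_x^v=\overline{\bigcup\nolimits_t I_x^t}
\]
is an $\cA_v$-measurable family of closed subgroups with $Y^v_{\gamma x}=\gamma Y^v_x$.

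\begin{Corollary}\label{inv}
For a.e.~$x$ the measure $\mu_x^\Pi$ is invariant under $Y_x^v$. The map $x\mapsto x+Y_x^v$ is measurable with respect to $\Pi\vee\sigma(M_t^v)$ for every $t$.
\end{Corollary}

\begin{proof}
We have $\mu_x^\Pi=\int\mu_y^{\cF_t}\,d\mu_x^\Pi(y)$, and $I_y^t=I_x^t$ for $\mu_x^\Pi$-a.e.~$y$. So $\mu_x^\Pi$ is invariant under each $I_x^t$, and its stabilizer is closed. The coset $x+Y_x^v$ is the sum of $Y_x^v$ and the support of $\mu_x^{\cF_t}$, both of which are $\cF_t$-measurable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Choose a weight $v_i$ of each $L_i$, and put $Y_x=\sum_iY_x^{v_i}$. This is an equivariant $\Pi$-measurable family of closed subgroups, and $\mu_x^\Pi$ is $Y_x$-invariant. Let $\cB'$ be the invariant $\sigma$-algebra generated by $\Pi$ and the map $x\mapsto x+Y_x$.

By Corollary~\ref{inv}, $\cB'\subset\Pi\vee\sigma(M_t^{v_i})$ for all $i$ and $t$. Theorem~\ref{density}(2) gives $c_i(\cB')=c_i(\Pi)$ for all $i$. So for every $\Lambda$
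\[
h(\Lambda|\cB')=h(\Lambda|\Pi)=h(\Lambda),
\]
and $h(\Lambda,\cB')=0$ by \eqref{AR}. Thus $\cB'=\Pi$. It follows that $\mu_x^\Pi$ is carried by the single coset $x+Y_x$. Being $Y_x$-invariant, it is the Haar measure of that coset.
\end{proof}

\section{Proof of Theorem~\ref{odometer}}\label{sec4}

We show that $Y_x$ can be recovered from the leaves in each of several directions, and so inherits the periodicity of each. Let $X_j$ be the dual group of $\W_{e_j}(K_j)$. For $J'\subset J$ let $\pr_{J'}$ be the projection of $X$ onto its subgroup $\prod_{j\in J'}X_j$. For a weight $v$, let $J(v)$ be the set of $j$ such that $v$ is a weight of $K_j$.

\begin{Lemma}\label{recover}
For every weight $v$ we have $\pr_{J(v)}Y_x=Y_x^v\subset Y_x$ a.e.
\end{Lemma}

\begin{proof}
Corollary~\ref{inv} gives $Y_x^v\subset Y_x$. The group $M_t^v$ contains $M_0$ and all summands with $j\notin J(v)$. Hence $Y_x^v\subset\prod_{j\in J(v)}X_j$, and so $Y_x^v\subset\pr_{J(v)}Y_x$.

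None of these groups depends on the order of the summands, so we may list those in $J(v)$ first. Let $m_1,\dots,m_a$ be their coordinates. Let $\cB'$ be generated by $\Pi$ and the map $x\mapsto\pr_{J(v)}x+Y_x^v$. By Corollary~\ref{inv} and Theorem~\ref{density}(2), $c_i(\cB')=c_i(\Pi)$ for $i\leq a$. Hence for every $\Lambda$
\[
h(\Lambda,\sigma(M_a)|\cB')=h(\Lambda,\sigma(M_a)|\Pi).
\]
As $\cB'\subset\Pi\vee\sigma(M_a)$, formula \eqref{AR} gives $h(\Lambda,\cB'|\Pi)=0$. So $\cB'=\Pi$. The projection of $\mu_x^\Pi$ is therefore carried by one coset of $Y_x^v$, which is the remaining inclusion.
\end{proof}

\begin{Lemma}\label{span}
If $K_j$ is the field of a nondegenerate prime, then it has finitely many weights whose kernels together generate a subgroup of finite index in $\Gamma$.
\end{Lemma}

\begin{proof}
Otherwise the kernels of all its weights lie in one subgroup $\Delta$ of rank $d-1$. By nondegeneracy, some $\Lambda\leq\Delta$ is generated by a transcendence basis of $K_j$. By \eqref{defect}, some weight $v$ of $K_j$ is injective on $\Lambda$. Then $\Lambda\cdot\ker v$ has rank $d$ and lies in $\Delta$, which is impossible.
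\end{proof}

\begin{proof}[Proof of Theorem~\ref{odometer}]
Divide $J$ into classes, putting two indices together if their fields have the same set of weights. The classes are the atoms of the algebra generated by the sets $J(v)$. By Lemma~\ref{recover}, each $\pr_{J(v)}$ maps $Y_x$ into itself. Also $\pr_J$ is the identity on $Y_x$, because $\sigma(M_0)\subset\Pi$. Taking products and differences of these projections, we obtain
\[
Y_x=\prod_{J'}\pr_{J'}Y_x,
\]
where $J'$ runs over the classes.

Fix a class $J'$, and let $v_1,\dots,v_b$ be weights of its fields as in Lemma~\ref{span}. For every $a\leq b$, Lemma~\ref{recover} gives $\pr_{J'}Y_x=\pr_{J'}Y_x^{v_a}$. So any bounded measurable function $f$ of $\pr_{J'}Y_x$ is measurable with respect to each $\cA_{v_a}$.

Let $P_{a,n}$ be the orthogonal projection onto the functions invariant under $(\ker v_a)^{N_{v_a}q^n}$. These projections commute, and $P_{a,n}f\to f$ as $n\to\infty$. Hence $P_{1,n}\cdots P_{b,n}f\to f$. The function on the left is invariant under $\Gamma^{Nq^n}$, provided that $N$ is a multiple of
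\begin{equation}\label{N}
[\Gamma:\ker v_1\cdots\ker v_b]\;N_{v_1}\cdots N_{v_b}.
\end{equation}
A common multiple over the classes proves the first assertion.

Now return to the original group $X$, to which the first assertion descends by \S\ref{standard}. Suppose that $\mu$ is ergodic under $\Gamma^{Nq}$. If some $\cI(\Gamma^{Nq^n})$ were nontrivial, there would be an eigenfunction whose character is nontrivial and of order dividing $Nq^n$. A suitable power of it would have a character of prime order dividing $Nq$, contrary to our assumption. So $Y_x$ is a.e.\ equal to one subgroup $Y$, which is $\Gamma$-invariant. By Theorem~\ref{main}, $\mu$ is $Y$-invariant and the map $X\to X/Y$ is $\Pi$-measurable.
\end{proof}

\section{Proof of Theorems~\ref{haar} and~\ref{disjoint}}

\begin{proof}[Proof of Theorem~\ref{haar}]
Here $q=p$. Take $N'=Np$, and let $Y$ be the subgroup given by Theorem~\ref{odometer}. If $Y\neq X_\p$, its dual is a proper quotient of $R/\p$, whose associated primes have dimension less than $k$. As for $M_0$ in \S\ref{standard}, every $\Lambda$ then has zero entropy relative to the factor $X_\p/Y$. This factor has zero entropy itself, which contradicts the assumption on $\mu$. So $Y=X_\p$, and $\mu$ is Haar measure.

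For Ledrappier's shift, $M$ is a submodule of $\F_2(t)=\W_1(\F_2(t))$ and $\Gamma$ is generated by $t$ and $1+t$. There is no need to pass to a subgroup in Lemma~\ref{embed}. The places $t=0$ and $t=1$ are the only ones of their weights, and have residue field $\F_2$. The kernels of these weights are generated by $1+t$ and by $t$. So \eqref{N} allows $N=1$, and $N'=2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{disjoint}]
Write $X_i=X_{\p_i}$, and let $k_i$ and $p_i$ be the dimension of $\p_i$ and the rational prime in it. We may assume $k=k_1\geq k_2$. Nontrivial characters of $X_i$ have infinite orbits, so Haar measure is ergodic under every subgroup of finite index. It has positive entropy under some subgroup of rank $k_i$. The preceding proof then shows that its $\sigma$-algebra $\Pi$, taken in rank $k_i$, is trivial.

Let $\mu$ be a joining other than the product. By Lemma~\ref{descent}, the measures $\mu_x^\Pi$ project to Haar measure on $X_1$. If $k_2<k$, the second coordinate would be $\Pi$-measurable and $\mu$ would be the product. So $k_2=k$, and $Y_x$ projects onto both factors. Equivalently, its annihilator $Y_x^\perp$ contains no nonzero element with a zero coordinate.

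As $\mu$ is not the product, there is $m=(m_1,m_2)\neq0$ for which the set $A=\{x:m\in Y_x^\perp\}$ has positive measure. Both $m_1$ and $m_2$ are nonzero. Since $p_1m=(0,p_1m_2)$, we must have $p_1=p_2=:p$. Let $N$ be given by Theorem~\ref{odometer} for $X_1\times X_2$, and let
\[
g=\sum_jg_j\gamma_j\in\p_1\cap\Z[\Gamma^N].
\]
The set $A$ is approximated by $\Gamma^{Np^n}$-invariant sets. So for large $n$ the set of $x$ with $\gamma_j^{p^n}x\in A$ for all $j$ has positive measure. For such $x$, the group $Y_x^\perp$ contains every $\gamma_j^{p^n}m$, and hence contains
\[
\sum_jg_j\gamma_j^{p^n}m=g^{p^n}m=(0,\,g^{p^n}m_2).
\]
It follows that $g^{p^n}m_2=0$, that is, $g\in\p_2$. By symmetry, $\p_1\cap\Z[\Gamma^N]=\p_2\cap\Z[\Gamma^N]$.

Conversely, suppose that both primes meet $\Z[\Gamma^n]$ in the same ideal $\mathfrak q$. The dual of $\Z[\Gamma^n]/\mathfrak q$ is then a common factor of the two $\Gamma^n$-actions. Take Haar measure on the fibre product over this factor, and average it over $\Gamma/\Gamma^n$. The result is a joining of the $\Gamma$-actions. Its Fourier coefficient at $(1,-1)\in R/\p_1\oplus R/\p_2$ is positive, so it is not the product.
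\end{proof}

\end{document}
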